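# Choiceless polynomial time with symmetric choice and linear algebra does not capture P

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a polynomial-time property of finite structures that is not definable in Choiceless Polynomial Time with counting (CPT), even when CPT is extended simultaneously by symmetric choice and by all linear-algebraic operators over all prime fields. In particular, neither the Lichter–Schweitzer logic CPT+WSC nor CPT with rank operators captures P, and neither does their combination. We also prove that choiceless isomorphism testing of bounded-degree graphs on $N$ vertices needs sets of size $2^{\Omega(N)}$, which is optimal. The main tool is a support theorem for symmetries that need not be automorphisms of the input.

## 1. Introduction

Anderson and Dawar [AD] characterised fixed-point logic with counting (FPC) by symmetric circuits. They proved that gates with small orbits have small supports, and then evaluated each gate from its support. Their motivation was the question whether some logic captures P. They close by explaining that they had hoped to reach the stronger logic CPT of Blass, Gurevich and Shelah [BGS].

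### Previous results

FPC does not capture P [CFI]. Three ways of strengthening it have been studied extensively.

* **Hereditarily finite sets.** These give CPT. Lower bounds for fragments of CPT and for function problems appear in [DRR, R, P]. A 2026 OpenAI preprint [O1] gives a superpolynomial lower bound separating CPT from P, using linear equations over $\mathbb F_3$.
* **Linear algebra.** Lichter [L1] separated rank logic [DGHL, GP] from P. Dawar, Grädel and Lichter [DGL] extended this to all the linear-algebraic operators of [DGP]. Their separating query is definable in CPT, while equations over $\mathbb F_3$ are solvable with rank operators. So neither separation applies to the combined logic.
* **Symmetric choice** [GH, DR]. Lichter [L2] showed that FPC with witnessed symmetric choice (WSC) does not capture P. Lichter and Schweitzer [LS] introduced CPT+WSC. They proved that it captures P on every class, closed under individualisation, on which it defines isomorphism. It is strictly stronger than CPT [O2].

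I cite [O1, O2] from memory, and no proof below depends on them. To my knowledge, neither CPT+WSC nor CPT with rank operators had been separated from P.

### New results

Section 2 defines *programs*, which combine all three mechanisms. The *width* of a terminating computation is the largest cardinality of a set that it evaluates.

**Theorem 1.** There is a polynomial-time decidable, isomorphism-closed class of finite structures over a fixed vocabulary that no program of polynomial width decides. In particular, CPT+WSC does not capture P, even when extended by rank operators or any other linear-algebraic operators over prime fields.

The programs in Theorem 1 have no time bound and need not witness their choices. They also have an oracle for the orbits of the input's automorphism group.

**Theorem 2.** There is a degree bound such that every choiceless program deciding isomorphism of graphs of that degree has width $2^{\Omega(N)}$ on $N$-vertex inputs, for infinitely many $N$. This holds even with linear-algebraic operators in all characteristics other than 2. Choiceless time and width $2^{O(N)}$ suffice.

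Theorem 1 does not cover symmetric choice combined with an interpretation operator [GH, L2], group-order logic [D], or solvability operators over rings.

### Method and credit

We use Cai–Fürer–Immerman (CFI) structures in which the shift around each face is a commutator in a nilpotent group of class two. A stabiliser of small index then contains almost all face shifts. I recall this device, on three-dimensional grids, from [O1]. Our transport of supported sets between structures is a version of the "forms" of [BGS, DRR]. Blocking choice by undefinable orbits also occurs in [L2].

There are three new ingredients.

1. Additional CFI layers destroy much of the noncommuting symmetry in a way that no program can detect. The destroyed symmetries survive as *virtual symmetries*. They still force small supports, but symmetric choice cannot use them.
2. Virtual symmetries act only on objects that already have small supports. We therefore prove the support bound and indistinguishability in one induction.
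3. Linear algebra in characteristic 2 is handled by a short gluing argument in a perfect group algebra. It replaces the "blurers" of [L1].

The proof of Theorem 1 is self-contained. Theorem 2 also uses known high-dimensional expanders.

## 2. Programs

The *objects* over a structure $\mathfrak A$ are its elements, called *atoms*, and the hereditarily finite sets built from them. An object is *pure* if it involves no atoms. Natural numbers and truth values are von Neumann ordinals. Terms are formed as follows.

1. **Basic terms.** These are variables, the usual CPT operations $\emptyset$, Atoms, Pair, Union, Unique and Card, the truth values of $=$, $\in$ and the input relations, and Boolean connectives. Unique returns the element of a singleton, and $\emptyset$ otherwise.

2. **Comprehension:** $\{\tau_1(\bar x,z): z\in\tau_0(\bar x),\ \tau_2(\bar x,z)=1\}$.

3. **Orbit test.** The term $\tau_1\approx\tau_2$ is true if an automorphism of $\mathfrak A$ maps the first value to the second.

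4. **Linear algebra.** One subterm gives a set $I$. Another gives a prime or $0$, specifying a prime field. Further subterms $\tau_i(\bar x,z,z')$, for $z,z'\in I$, give a tuple of $I\times I$ matrices over that field. (Invalid numbers are read as $0$.) The value is a pure object, given by an arbitrary fixed function of the field and the simultaneous similarity class of the tuple. The rank of a rectangular matrix is a special case.

5. **Iteration with symmetric choice.** This term has subterms $\tau_{\rm ch},\tau_{\rm step},\tau_{\rm out}$. Let $\bar x$ be the values of its free variables, and let $y_0=\emptyset$. Given $y_i$, put $O_i=\tau_{\rm ch}(\bar x,y_i)$. If $O_i$ is not an orbit of $\operatorname{Aut}(\mathfrak A,\bar x,y_i)$, return $\emptyset$. Otherwise choose $z_i\in O_i$ and put $y_{i+1}=\tau_{\rm step}(\bar x,y_i,z_i)$. When $y_{i+1}=y_i$, stop. Return $\tau_{\rm out}(\bar x,y_i)$ if this object is fixed by $\operatorname{Aut}(\mathfrak A,\bar x)$, and $\emptyset$ otherwise.

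In two runs of an iteration, the pairs $(y_i,z_i)$ are conjugate under $\operatorname{Aut}(\mathfrak A,\bar x)$, by induction on $i$. Hence termination and values do not depend on the choices, and evaluation commutes with isomorphisms.

A *program* is a closed term, and it accepts if its value is $1$. An evaluation has *width at most $s$* if it terminates and every value of a subterm occurring in it has at most $s$ elements. A program is *choiceless* if it has no orbit tests and every choice term is $\{\emptyset\}$.

**Relation to CPT+WSC.** Ordinary iteration is the case $\tau_{\rm ch}=\{\emptyset\}$, $\tau_{\rm out}=y$. The polynomial cut-offs of CPT can be programmed with counters.

To simulate the operator of [LS], let the state record all stages so far, since witnessing automorphisms must fix them. Replace an empty choice set by $\{\emptyset\}$. The output term checks the witnessing automorphisms, which is an ordinary CPT computation. It returns a code for true, false or error, with error coded by $\emptyset$. A choice set that is not an orbit cannot be witnessed, so returning $\emptyset$ in that case is correct. Errors are propagated explicitly.

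Thus every sentence of CPT+WSC, with or without linear-algebraic operators, is equivalent to a program of polynomial width.

## 3. The structures

Fix a program $\Pi$. Rename its bound variables apart, and let $d\ge1$ bound their number. We run one construction in two settings: Setting I for Theorem 1 and Setting II for Theorem 2. In Setting II, $\Pi$ is choiceless and does not use characteristic 2.

### 3.1 Parameters

Both settings use a connected oriented graph $G=(U,E)$ of degree at most $D$, a root $o\in U$, and a set $F$ of cycles called *faces*. Let $\chi_f\in\{0,\pm1\}^E$ be the unit flow around $f$. Let $\partial$ be the net-outflow map, with coefficients in any abelian group.

Each setting specifies a width $s$, a support bound $k$, a ring $R=\mathbb Z/m$, integers $n,t,a$, and a set $J\ni0$ of *layers*. We put
$$b=dk,\qquad \Delta=(d+D+2)b,\qquad V=(R^t\times R^t)^F .$$
Each layer $j$ has a $t\times t$ zero-one matrix $B_j$. We need two properties.

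* **(Rank)** Every nonempty sum of distinct $B_j$ has rank at least $t/4$ modulo 2.
* **(Conn)** For $Z\subseteq E$ with $|Z|\le\Delta$, the graph $G-Z$ has a component with more than $|U|/2$ vertices, called its *giant*.

**Setting I.** Let a positive integer exponent $c_0$ be given. Make the following choices in order.

* Put $D=6$ and $k=48(296c_0d)^3$.
* Let $G$ be the grid $[\ell]^3$ with $\ell=2\Delta+1$, oriented from even to odd vertices. Its faces are the unit squares.
* Put $t=8|F|$. Let $J$ consist of $0$ and the $2t|F|$ coordinate positions of $V$.
* Let $n$ be a power of 2 with $n\ge\max(\theta,|J||E|)$. The integer $\theta$ is defined in Section 5 and depends only on $G,b,\Delta$.
* Put $m=n^4$, $s=n^{37c_0t}$ and $a=37c_0dt$, so that $s^d=n^a$.

For (Conn), more than half of the planes $x_1=\text{const}$ contain no edge of $Z$, and the same holds for some plane $x_2=\text{const}$. The union of these planes is connected.

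For (Rank), at most $2^{t^2/2}$ binary $t\times t$ matrices have rank at most $t/4$. As long as fewer than $t^2/2$ matrices have been chosen, some matrix therefore differs from every element of their span by rank more than $t/4$. Since $|J|\le t^2/2$, a greedy choice works.

**Setting II.** Write $|\xi|$ for the number of nonzero entries of $\xi$, and $\delta$ for the coboundary map. There are constants $D\ge6$ and $\eta>0$, and arbitrarily large connected two-dimensional simplicial complexes $(U,E,F)$ of degree at most $D$, with these properties.

* **(E1)** At least $\eta|S|$ edges leave each $S\subseteq U$ with $|S|\le|U|/2$.
* **(E2)** For every abelian group $B$ and every $\xi\in B^E$, there is a cocycle $\zeta\in B^E$ with $|\xi-\zeta|\le|\delta\xi|/\eta$.
* **(E3)** Every cocycle $\zeta\in\mathbb F_2^E$ with $|\zeta|<\eta|U|$ is a coboundary.

The 2-skeleta of the three-dimensional complexes of [LSV], over a large fixed residue field, are examples. See [KKL, EK] for (E1) and (E3). See [DD, Theorem 1.1] for (E2) with a constant independent of $B$. Bounded degree makes the weighted norms in those papers equivalent to normalised counting.

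Take such a complex. Put $m=2$, $n=t=1$, $J=\{0\}$ and $B_0=(1)$. Put $s=2^{s_0}$, $a=ds_0$ and $k=\lceil 8a/\eta\rceil$, where $s_0$ is the largest integer giving $\Delta<\eta|U|/2$. Then $s_0=\Theta(|U|)$, with constants depending only on $d$. If $G-Z$ has no giant, (E1) gives $|Z|\ge\eta|U|/2$. This proves (Conn).

### 3.2 The group and the relations

Write $\alpha\in V$ as $(\alpha'_f,\alpha''_f)_{f\in F}$. Define a bilinear map $\beta:V\times V\to(R^J)^E$ by
$$\beta(\alpha,\tilde\alpha)_{j,e}=\sum_f\chi_f(e)\,(\alpha'_f)^{\mathsf T}B_j\,\tilde\alpha''_f .$$
Its values satisfy $\partial\beta=0$. Let $\Gamma=V\times(R^J)^E$ with product
$$(\alpha,g)(\tilde\alpha,\tilde g)=(\alpha+\tilde\alpha,\ g+\tilde g+\beta(\alpha,\tilde\alpha)).$$
The elements $(0,g)$ are central, and we identify them with $g$. The commutator of the two displayed factors is $\beta(\alpha,\tilde\alpha)-\beta(\tilde\alpha,\alpha)$.

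Each layer $j\ne0$ is a coordinate of $V$ belonging to some face. Choose a vertex $v_j$ of that face. Define $L:V\to(R^J)^U$ by $L(\alpha)_{j,v_j}=n^3\alpha_j$ for $j\neq 0$, with all other entries zero. In Setting II, $L=0$. The map
$$\rho(\alpha,g)=\partial g-L(\alpha)$$
is a homomorphism $\Gamma\to(R^J)^U$. Put $\Gamma_0=\ker\rho$.

Let $\alpha|_e$ be the restriction of $\alpha$ to the faces containing $e$. For $\gamma=(\alpha,g)$ put
$$\gamma_{j,e}=(j,e,\alpha|_e,g_{j,e}).$$
These quadruples form the set $\Omega$ of atoms. The atoms with a given $(j,e)$ form a *fibre*, which is a quotient group of $\Gamma$. So $\Gamma$ acts faithfully on $\Omega$ by left multiplication.

In Setting I an edge lies in at most four faces, so
$$|\Omega|\le|J||E|\,n^{4(8t+1)}\le n^{37t},\qquad\text{and hence}\qquad|\Omega|^{c_0}\le s. \tag{1}$$
In Setting II the fibres have bounded size and $|\Omega|=\Theta(|U|)$.

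For $r\in(R^J)^U$, the structure $\mathfrak A_r$ has universe $\Omega$ and three relations.

* **Succ** contains the pairs $((0,e,\alpha|_e,c),(0,e,\alpha|_e,c+1))$. It involves only layer $0$.
* **Sum** contains the tuples $(\gamma_{j,e})_{e\ni v}$ with $j\in J$, $v\in U$, $\gamma\in\Gamma$ and $\rho(\gamma)_{j,v}=r_{j,v}$. The edges at $v$ are listed in a fixed order, and the last entry is repeated to reach arity $D$.
* A 4-ary relation, independent of $r$, is a linear preorder on pairs of atoms whose classes are the $\Gamma$-orbits.

The tuple $(\gamma_{j,e})_{e\ni v}$ determines $j$, $v$ and $\rho(\gamma)_{j,v}$. Consequently Sum determines $r$.

**Lemma 3.** Each $\gamma\in\Gamma$ is an isomorphism $\mathfrak A_r\to\mathfrak A_{r+\rho(\gamma)}$. For every $r$ we have $\operatorname{Aut}(\mathfrak A_r)=\Gamma_0$. In Setting I, the image of $\Gamma_0$ in $V$ lies in $nV$.

*Proof.* The first claim follows from the definitions.

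An automorphism preserves every $\Gamma$-orbit of pairs, and hence every fibre. Since $\Gamma$ induces a regular group on each fibre, the automorphism acts there by a left multiplication. If the edges of two atoms share a face $f$, the difference of their $f$-coordinates is constant on the orbit of the pair. So the $V$-components of these left multiplications agree wherever they overlap, and the automorphism lies in $\Gamma$. By the first claim it lies in $\Gamma_0$.

Finally, summing $\partial g=L(\alpha)$ over $U$ gives $n^3\alpha_j=0$ for every coordinate $j$. In Setting I this means $\alpha\in nV$. ∎

For $u\in R^J$, write $\mathfrak A^u=\mathfrak A_{u1_o}$, where $1_o$ is the indicator of the root. Put $\mathfrak A=\mathfrak A^0$. Put $\mathfrak B=\mathfrak A^{u^*}$, where $u^*$ equals $n^3$ in layer $0$ and zero in the other layers.

### 3.3 The polynomial-time property

Given any structure in this vocabulary, let $m$ be the largest size of a connected component of Succ. Introduce an unknown $X_x$ for each element $x$, and consider the equations
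$$X_y=X_x+1\quad\text{for }(x,y)\in\mathrm{Succ},\qquad \sum_{x\in\{x_1,\dots,x_D\}}X_x=0\quad\text{for }(x_1,\dots,x_D)\in\mathrm{Sum}.$$
Let $\mathcal L$ be the class of structures whose system is solvable modulo $m$. It is isomorphism-closed. It lies in P because integer linear systems can be solved in polynomial time [KB].

**Lemma 4.** $\mathfrak A\in\mathcal L$ and $\mathfrak B\notin\mathcal L$.

*Proof.* In both settings $(\partial g)_v=\pm\sum_{e\ni v}g_e$. For $\mathfrak A$, assign to each atom of layer $0$ its last coordinate, and assign $0$ to all other atoms. This is a solution.

A solution for $\mathfrak A_r$ has $X_{(0,e,0,c)}=c+g_e$ for some $g\in R^E$. The Sum equations then give $r_{0,v}+(\partial g)_v=0$ for all $v$. Thus $\sum_v r_{0,v}=0$, which fails for $\mathfrak B$. ∎

## 4. Transporting supported objects

Put
$$A=(n^2R)^J,\qquad H=(n^3R)^J,\qquad K=\{g\in A^E:\partial g=0\}.$$
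The group $K$ is central in $\Gamma$ and is contained in $\Gamma_0$. For $X\subseteq E$, let $K(X)$ consist of the elements of $K$ that vanish on $X$. We say that $X$ *supports* an object if $K(X)$ fixes that object. An object is *$k$-local* if it and all members of its transitive closure have supports of size at most $k$.

Give each $b$-local object $x$ a designated support $\operatorname{sp}(x)$. For an atom on the edge $e$, take $\{e\}$. For a set, take the first support of minimum size in a fixed ordering of the subsets of $E$. The latter depends only on the stabiliser of $x$ in $K$. Since $K$ is central, $\Gamma$ preserves locality and designated supports. For a tuple, $\operatorname{sp}$ denotes the union of the supports of its entries.

For $|Z|\le\Delta$, define the set of *shifts with domain $Z$* by
$$P(Z)=\{(u,g|_Z):\ u\in H,\ g\in A^E,\ \partial g=u(1_o-1_w)\text{ for some }w\text{ in the giant of }G-Z\}.$$
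We call $u$ the *charge* of the shift.

By adding flow along a path in $G-Z$, we can move $w$ to any prescribed vertex of the giant. Thus $P(Z)$ is an abelian group. Every charge in $H$ occurs, and the shifts of charge zero are the restrictions of elements of $K$. This has two consequences, which we use throughout.

* For $Z\subseteq Z'$, restriction $P(Z')\to P(Z)$ is surjective. Restriction always retains the charge.
* Two shifts with the same domain and the same restriction to $X$ differ by an element of $K(X)$.

Let $x$ be $b$-local, and let $h=(u,g|_Z)$ be a shift with $Z\supseteq\operatorname{sp}(x)$. Define $h*x$ recursively. If $x$ is an atom in the fibre $(j,e)$, add $g_{j,e}$ to its last coordinate. If $x$ is a set, put
$$h*x=\{h'*y:\ y\in x,\ h'\in P(\operatorname{sp}(x,y)),\ h'|_{\operatorname{sp}(x)}=h|_{\operatorname{sp}(x)}\}.$$
This depends only on $h|_{\operatorname{sp}(x)}$. It maps atoms to atoms, and sets to sets of the same set-theoretic rank. Tuples are transported entrywise.

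**Lemma 5.** The following hold for $b$-local objects and shifts defined on their supports.

(a) For $\gamma\in\Gamma$ and $\kappa\in K$, we have $\gamma(h*x)=h*(\gamma x)$ and $(h+\kappa)*x=\kappa(h*x)$. If $h=0$ or $x$ is pure, then $h*x=x$.

(b) $h*x=h*y$ if and only if $x=y$. Also $h*y\in h*x$ if and only if $y\in x$.

(c) The object $h*x$ is $b$-local, with the same $\Gamma$-stabiliser and designated support as $x$. Moreover $\tilde h*(h*x)=(\tilde h+h)*x$.

(d) Let $h\in P(Z)$ with $|Z|+b\le\Delta$. For each $Y$ of size at most $b$, choose an extension $h_Y\in P(Z\cup Y)$ of $h$. If $x$ is a set, then $y\mapsto h_{\operatorname{sp}(y)}*y$ is a bijection $x\to h*x$.

*Proof.* (a) Use induction on rank. The claims are clear for atoms. For sets, $\gamma$ preserves designated supports, and the extensions of $h+\kappa$ are the extensions of $h$ plus $\kappa$. The extensions of the zero shift on $\operatorname{sp}(x)$ come from $K(\operatorname{sp}(x))$, which permutes the elements of $x$. The claim for pure sets is immediate by induction.

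(b) The implications from right to left follow from the definition. We prove the converses together, by induction on rank. Equality of atoms is clear.

Suppose $h*y\in h*x$. Then $h*y=h'*y'$, where $y'\in x$ and $h'$ agrees with $h$ on $\operatorname{sp}(x)$. Restrict $h$ to $\operatorname{sp}(x,y)$, and then extend both shifts to $\operatorname{sp}(x,y,y')$. Now $h'=h+\kappa$ for some $\kappa\in K(\operatorname{sp}(x))$. By (a), $h*y=h*(\kappa y')$. These objects have smaller rank than $x$, so $y=\kappa y'\in x$.

Suppose $h*x=h*y$ for sets $x,y$. For $z\in x$, extend $h|_{\operatorname{sp}(x,y)}$ to cover $\operatorname{sp}(z)$. Then $h*z\in h*y$, so $z\in y$ by the previous paragraph. By symmetry, $x=y$.

(c) By (a) and (b), $\gamma$ fixes $h*x$ exactly when it fixes $x$. This gives the claim about supports, and locality follows by induction. The composition law also follows by induction, since sums of extensions of $\tilde h$ and $h$ are exactly the extensions of $\tilde h+h$.

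(d) Two elements with the same image have the same designated support by (c), and so are equal by (b). For surjectivity, consider $h'*y$ as in the definition of $h*x$. On $\operatorname{sp}(x,y)$ we have $h'=h_{\operatorname{sp}(y)}+\kappa$ with $\kappa\in K(\operatorname{sp}(x))$. So $h'*y$ is the image of $\kappa y\in x$. ∎

## 5. Transport preserves linear algebra

For a set $Q$, let $\mathbb F[Q]$ be the space of finite formal linear combinations of its points. Maps between sets extend linearly. The *mass* of a combination is the sum of its coefficients.

**Lemma 6 (gluing).** Let $C\le\mathbb Q^E$ be a subspace. For each $Y\subseteq E$ with $|Y|\le6b$, let $Q_Y\subseteq\mathbb Q^Y$ be a coset of $C|_Y$. Assume that restriction maps $Q_Y$ into $Q_{Y'}$ whenever $Y'\subseteq Y$. Then there are $\mu_Y\in\mathbb F_2[Q_Y]$, for $|Y|\le2b$, that have mass 1 and are compatible with restriction.

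*Proof.* Let $T$ be a rational vector space. For a subspace $T'$, let $I(T')$ be the ideal of the group algebra $\mathbb F_2[T]$ spanned by the elements $[x+y]-[x]$ with $x\in T$ and $y\in T'$.

*Claim. If finitely many cosets $x_i+I_i$ of such ideals intersect pairwise, then they have a common element.*

By induction, choose $x$ in the first $q-1$ cosets. Then $y=x-x_q$ lies in $I_i+I_q$ for every $i<q$. Multiplying these memberships gives
$$y^{2^q}\in\Big(\bigcap_{i<q}I_i\Big)+I_q .$$
Squaring is the linear map $[v]\mapsto[2v]$. It is an automorphism of $\mathbb F_2[T]$ that maps each $I_i$ onto itself. Hence $y=y_1+y_2$ with $y_1\in\bigcap_{i<q}I_i$ and $y_2\in I_q$. Then $x-y_1$ lies in all $q$ cosets, which proves the claim.

All restriction maps $Q_Y\to Q_{Y'}$ are surjective. Call $\mu\in\mathbb F_2[Q_Y]$ and $\mu'\in\mathbb F_2[Q_{Y'}]$ *coupled* if they are restrictions of a single element of $\mathbb F_2[Q_{Y\cup Y'}]$.

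List the sets of size at most $2b$ as $Y_1=\emptyset,Y_2,\dots$. Let $\mu_{Y_1}$ be the single point of $Q_\emptyset$. Suppose pairwise coupled elements $\mu_{Y_i}$ have been chosen for $i<q$. Choose a base point to identify $Q_{Y_q}$ with $T=C|_{Y_q}$.

The lifts of $\mu_{Y_i}$ to $Y_i\cup Y_q$ form a coset of the kernel of restriction. That kernel is spanned by differences of points that agree on $Y_i$. So the elements of $\mathbb F_2[T]$ coupled with $\mu_{Y_i}$ form a coset of $I(T_i)$, where
$$T_i=\{c|_{Y_q}:\ c\in C,\ c|_{Y_i}=0\}.$$

Any two of these cosets meet. Indeed, take a common lift of $\mu_{Y_i}$ and $\mu_{Y_j}$, lift it to $Y_i\cup Y_j\cup Y_q$, and restrict it to $Y_q$. By the claim, we can choose $\mu_{Y_q}$ coupled with all its predecessors.

For nested sets, being coupled means being compatible with restriction. Compatibility with $\mu_\emptyset$ gives mass 1. ∎

**Definition of $\theta$.** For each $Z$ with $|Z|+6b\le\Delta$, fix a vertex $w_Z$ in the giant of $G-Z$. Let $Q_Y$ consist of the restrictions to $Y$ of all $\varphi\in\mathbb Q^E$ satisfying
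$$\varphi|_Z=0,\qquad \partial\varphi=1_{w_Z}-1_w\ \text{ for some $w$ in the giant of }G-(Z\cup Y). \tag{2}$$
Moving $w$ within the giant shows that $Q_Y$ is a coset of $C|_Y$, where $C$ is the rational cycle space of $G-Z$. Apply Lemma 6. For every point occurring in some $\mu_Y$, choose a flow $\varphi$ as in (2) that restricts to it.

Over all $Z$, only finitely many flows are chosen. Let $\theta$ be a positive common denominator of their entries. It depends only on $G,b,\Delta$.

**Lemma 7.** Let $I$ be a $b$-local set, let $Z\supseteq\operatorname{sp}(I)$ satisfy $|Z|+6b\le\Delta$, and let $h\in P(Z)$. Let $\mathbb F$ be a prime field, with $\mathbb F\neq\mathbb F_2$ in Setting II. There is an invertible linear map $S:\mathbb F[I]\to\mathbb F[h*I]$ such that $M'S=SM$ for all matrices $M,M'$ that satisfy
$$M'(h'*z,\,h'*z')=M(z,z') \tag{3}$$
for all $z,z'\in I$ and all extensions $h'$ of $h$ to $Z\cup\operatorname{sp}(z,z')$.

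*Proof.* Let $\operatorname{Ext}(Y)$ be the set of extensions of $h$ to $Z\cup Y$. The abelian 2-group $K_0=K(Z)$ acts transitively on it.

Partition $I$ and $I'=h*I$ into blocks $I_Y$ and $I'_Y$ according to designated support. By Lemma 5, each $h'\in\operatorname{Ext}(Y)$ gives a bijection $I_Y\to I'_Y$. Let $T_Y(h')$ be its matrix. For $h'\in\operatorname{Ext}(Y\cup Y')$, condition (3) says
$$M'_{Y,Y'}\,T_{Y'}(h')=T_Y(h')\,M_{Y,Y'}. \tag{4}$$

Suppose we have $\nu_Y\in\mathbb F[\operatorname{Ext}(Y)]$, for $|Y|\le2b$, compatible with restriction. Let $S$ be block diagonal with blocks $T_Y(\nu_Y)$, where $T_Y$ is extended linearly. Summing (4) with the coefficients of $\nu_{Y\cup Y'}$ gives $M'S=SM$.

Fix $h_Y\in\operatorname{Ext}(Y)$ and write $\nu_Y=\psi_Y[h_Y]$ with $\psi_Y\in\mathbb F[K_0]$. By Lemma 5(a), $T_Y(\nu_Y)=T_Y(h_Y)\psi_Y$. So it suffices to find a compatible family for which each $\psi_Y$ acts invertibly on $\mathbb F[I]$.

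*Characteristic 2.* Write $h=(u,g|_Z)$ with $\partial g=u(1_o-1_{w_Z})$. The 2-part of $\theta$ divides $n$, and its odd part is a unit in $R$. Since $u\in(n^3R)^J$, we can write $u=\theta u'$ with $u'\in A$.

If $\varphi$ satisfies (2) and $\theta\varphi$ is integral, then
$$\big(u,\ (g+u'\cdot(\theta\varphi))|_{Z\cup Y}\big)\in\operatorname{Ext}(Y).$$
This shift depends only on $\varphi|_Y$, and its construction commutes with restriction. So the images $\nu_Y$ of the $\mu_Y$ are compatible and have mass 1. The exponent of $K_0$ divides $m$, which is a power of 2. Repeated squaring in $\mathbb F_2[K_0]$ therefore gives $\psi_Y^m=1$.

*Other characteristics.* Here we use semisimplicity, as in [DGP]. The algebra $\mathbb F[K_0]$ is a product of fields. Let $\varepsilon$ range over its primitive idempotents that do not annihilate $\mathbb F[I]$. For each of them, choose $z_\varepsilon\in I$ with $\varepsilon z_\varepsilon\ne0$, and choose $h_\varepsilon\in\operatorname{Ext}(\operatorname{sp}(z_\varepsilon))$.

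If $\kappa\in K_0$ fixes $z_\varepsilon$, then $(\kappa-1)\varepsilon$ annihilates $\varepsilon z_\varepsilon$. Since $\varepsilon\mathbb F[K_0]$ is a field, this forces $\kappa\varepsilon=\varepsilon$.

Extend $h_\varepsilon$ to cover $Y$, and let $h_{\varepsilon,Y}$ be the restriction of this extension to $Z\cup Y$. Two choices differ by an element of $K(Z\cup\operatorname{sp}(z_\varepsilon))$, which fixes $z_\varepsilon$. Hence
$$\nu_Y=\sum_\varepsilon\varepsilon\,[h_{\varepsilon,Y}]$$
does not depend on the choice of extensions, and so the family is compatible. We can take $\psi_Y=\sum_\varepsilon\varepsilon\kappa_\varepsilon$ with $\kappa_\varepsilon\in K_0$. Its inverse on $\mathbb F[I]$ is $\sum_\varepsilon\varepsilon\kappa_\varepsilon^{-1}$. ∎

## 6. Virtual symmetries and the support theorem

The group of *virtual symmetries* with domain $Z$ is
$$\Sigma(Z)=\{(\gamma,h)\in\Gamma\times P(Z):\ \rho(\gamma)=-u1_o,\text{ where $u$ is the charge of $h$}\}.$$
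In such a pair, $\gamma$ is an isomorphism $\mathfrak A^u\to\mathfrak A$. By Lemma 5, $\Sigma(Z)$ acts by $x\mapsto\gamma(h*x)$ on the $b$-local objects with $\operatorname{sp}(x)\subseteq Z$, and this action preserves membership. The automorphisms of $\mathfrak A$ appear as the subgroup $\Gamma_0\times\{0\}$.

The projection $\Sigma(Z)\to V$ is surjective. Given $\alpha$, put $u=\sum_vL(\alpha)_v\in H$. Since $G$ is connected, there is a $g$ with $\partial g=L(\alpha)-u1_o$. Pair $(\alpha,g)$ with any shift of charge $u$.

For a tuple $\bar x$, let $W(\bar x)\le V$ be the image of its pointwise stabiliser in $\Sigma(Z)$. Because shifts extend, this does not depend on the choice of $Z\supseteq\operatorname{sp}(\bar x)$. Put $V_0=nV$ in Setting I and $V_0=0$ in Setting II, and define
$$\iota(\bar x)=[V:W(\bar x)+V_0].$$
The empty tuple has $\iota=1$, and passing to a subtuple does not increase $\iota$.

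**Theorem 8 (support theorem).** If $x$ is $b$-local and $\iota(x)\le s^d$, then $x$ has a support of size at most $k$.

*Proof.* Put $W=W(x)$.

**Step 1.** *There is a basis of $V$ such that all but at most $a$ of its members span a submodule $V_1$ with $nV_1\subseteq W$.*

In Setting II, $W$ has codimension at most $a$, and we take $V_1=W$.

In Setting I, Smith normal form gives a basis $(\mathbf e_i)$ with $W=\bigoplus d_iR\,\mathbf e_i$, where each $d_i$ divides $m$. Then
$$\prod_i\min(d_i,n)=\iota(x)\le n^a.$$
So at most $a$ of the $d_i$ are at least $n$. The others divide $n$, and we let their basis vectors span $V_1$.

**Step 2.** *There is $F_0\subseteq F$ with $|F_0|\le8a/t$ such that $c\chi_f$ fixes $x$ for all $c\in A$ and $f\notin F_0$.*

Define $\omega:V\times V\to(R^J)^F$ by
$$\omega(\alpha,\tilde\alpha)_{j,f}=(\alpha'_f)^{\mathsf T}B_j\tilde\alpha''_f-(\tilde\alpha'_f)^{\mathsf T}B_j\alpha''_f .$$
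Let $\mathcal C$ be the subgroup generated by $\omega(V_1,V_1)$.

For $\alpha,\tilde\alpha\in V_1$, there are virtual symmetries that fix $x$ and project to $n\alpha$ and $n\tilde\alpha$. Since $P(Z)$ is abelian, their commutator is the actual automorphism $n^2\sum_f\omega(\alpha,\tilde\alpha)_f\chi_f$. Therefore
$$n^2\sum_f y_f\chi_f\ \text{ fixes $x$ for every }y\in\mathcal C. \tag{5}$$

For a matrix over $R$, let $\operatorname{rk}$ be the least number of generators of its column module. This equals the number of its nonzero Smith invariants. It is subadditive, additive on block sums, and invariant under transposition and changes of basis.

Let $\lambda\in(R^J)^F$ annihilate $\mathcal C$ under the standard pairing. The bilinear form $\langle\lambda,\omega\rangle$ vanishes on $V_1\times V_1$. In the basis of Step 1, its nonzero entries lie in at most $a$ rows and $a$ columns. So it has $\operatorname{rk}\le2a$.

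In the standard basis the same form is block diagonal, with blocks
$$\begin{pmatrix}0&M_f\\-M_f^{\mathsf T}&0\end{pmatrix},\qquad M_f=\sum_j\lambda_{j,f}B_j .$$
If $\lambda_f\ne0$, then $M_f=2^iM$, where $2^i\ne0$ in $R$ and $M$ reduces modulo 2 to a nonempty sum of distinct $B_j$. By (Rank), $M$ has at least $t/4$ Smith invariants that are units. So the block has $\operatorname{rk}\ge t/2$. It follows that $\lambda_f\ne0$ for at most $4a/t$ faces.

Let $F_0$ be the set of faces at which some $\lambda\in\mathcal C^\perp$ is nonzero. A uniformly random element of the group $\mathcal C^\perp$ is nonzero at each such face with probability at least $1/2$. Hence $|F_0|\le8a/t$.

By duality for finite abelian groups, $\mathcal C=\mathcal C^{\perp\perp}$. So $\mathcal C$ contains every vector that vanishes on $F_0$, and (5) completes Step 2.

**Step 3 in Setting I.** Here $|F_0|\le296c_0d$. For each of the three directions, call a coordinate value *dirty* if it occurs at a vertex of a face in $F_0$. Each direction has at most $2|F_0|<\ell$ dirty values. Call a vertex *bad* if all three of its coordinates are dirty. Let $X$ be the set of edges that meet a bad vertex. Then $|X|\le6(2|F_0|)^3\le k$.

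Let $\mathcal Q$ be the solid cubical complex on the grid, and let $\mathcal Q'$ consist of its cells with no bad vertex. Let $\mathcal P$ be the path on $[\ell]$, and let $\mathcal P_i$ be its subcomplex induced by the values that are not dirty in direction $i$.

A product cell has a bad vertex exactly when each of its three factors has a dirty vertex. So the integral chain complex of $(\mathcal Q,\mathcal Q')$ is the tensor product of those of the three pairs $(\mathcal P,\mathcal P_i)$. Each $\mathcal P_i$ is nonempty, so each factor has free homology concentrated in degree 1. The Künneth formula gives $H_2(\mathcal Q,\mathcal Q')=0$. Since $H_1(\mathcal Q)=0$, we get $H_1(\mathcal Q')=0$. By universal coefficients the same holds with coefficients in $A$.

Every element of $K(X)$ is a cycle in $\mathcal Q'$. It is therefore a sum of flows $c\chi_f$ with $c\in A$ and $f$ a square of $\mathcal Q'$. No such square is in $F_0$. By Step 2, $X$ supports $x$.

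**Step 3 in Setting II.** Let $B$ be the quotient of $K$ by the stabiliser of $x$. It is an $\mathbb F_2$-vector space. The quotient map factors through restriction to $\operatorname{sp}(x)$. So it has the form $\kappa\mapsto\sum_e\kappa_e\xi_e$ for some $\xi\in B^E$ with $|\xi|\le b$.

By Step 2, $|\delta\xi|\le8a$. By (E2), there is a cocycle $\zeta$ with $|\xi-\zeta|\le k$. Then $|\zeta|\le b+k<\eta|U|$. Applying (E3) to each coordinate of $B$ shows that $\zeta$ is a coboundary, so it pairs to zero with $K$. Thus $\xi-\zeta$ also represents the quotient map, and the edges on which it is nonzero support $x$. ∎

## 7. The main induction

A computation step can enlarge supports from $k$ to $b=dk$. Theorem 8 brings them back to $k$.

**Proposition 9.** Let $\tau$ be a subterm of $\Pi$ in the scope of $q$ bound variables. Let $\bar x$ assign $k$-local objects to some of these variables, including all those free in $\tau$. Suppose that $\iota(\bar x)\le s^q$, and that $\tau(\bar x)$ evaluates in $\mathfrak A$ to $y$ with width at most $s$. Then $y$ is $k$-local, and
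$$\tau^{\mathfrak A^u}(h*\bar x)=h*y \tag{T}$$
for every shift $h$, of any charge $u\in H$, whose domain contains $\operatorname{sp}(\bar x,y)$.

*Proof.* We first record three consequences of (T), valid whenever $y$ is $b$-local.

**(i)** *We have $\iota(\bar x,y)=\iota(\bar x)$.* For a virtual symmetry $\sigma=(\gamma,h)$, apply the isomorphism $\gamma:\mathfrak A^u\to\mathfrak A$ to (T). This gives $\tau^{\mathfrak A}(\sigma\bar x)=\sigma y$. So a virtual symmetry that fixes $\bar x$ also fixes $y$.

**(ii)** *For $z,z'\in y$, we have $\iota(\bar x,z)\le s\,\iota(\bar x)$ and $\iota(\bar x,z,z')\le s^2\iota(\bar x)$.* The stabiliser of $\bar x$ fixes $y$, so it maps $z$ and $z'$ into $y$. Since $|y|\le s$, the orbit–stabiliser theorem gives the bounds.

**(iii)** *In Setting I, if $y$ is an orbit of $\operatorname{Aut}(\mathfrak A,\bar x)$ and $z\in y$, then $\iota(\bar x,z)=\iota(\bar x)$.* Let $\sigma$ be a virtual symmetry fixing $\bar x$. Then $\sigma z\in y$, so some automorphism $\gamma_0$ fixing $\bar x$ satisfies $\gamma_0\sigma z=z$. By Lemma 3, the images of $\gamma_0\sigma$ and $\sigma$ in $V$ differ by an element of $V_0$. Hence $W(\bar x)\subseteq W(\bar x,z)+V_0$.

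We now use induction on $\tau$. In each case below, the induction hypothesis applies to all evaluations of immediate subterms. Every element of $y$ is then $k$-local, because it is an atom, a pure object, a value of a subterm, or a member of the transitive closure of such a value.

The group $K(\operatorname{sp}(\bar x))$ consists of automorphisms fixing $\bar x$, so it fixes $y$. Since $|\operatorname{sp}(\bar x)|\le dk=b$, the object $y$ is $b$-local and (T) makes sense. Once (T) is proved, (i) gives $\iota(y)\le s^d$, and Theorem 8 shows that $y$ is $k$-local.

It remains to treat each kind of term. We restrict $h$ to $\operatorname{sp}(\bar x,y)$ and extend it as needed. No domain below involves more than $d+D+2$ designated supports, so all domains have size at most $\Delta$.

*Set operations and connectives.* Extend $h$ to the values of the arguments. By Lemma 5, transport preserves equality, membership, cardinality and being an atom, and it fixes pure objects. This handles every operation except Union.

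For Union, let $x$ be the argument. By Lemma 5(b,d), both $h*\bigcup x$ and $\bigcup(h*x)$ consist of the objects $h'*z$ with $z\in z'\in x$, where $h'$ extends $h$ to cover $\operatorname{sp}(z,z')$.

*Input relations.* On a tuple of atoms, $h=(u,g|_Z)$ acts as the element $g\in\Gamma$. This preserves Succ, the preorder, and the property of having the form $(\gamma_{j,e})_{e\ni v}$.

For a tuple of that form, $Z$ contains every edge at $v$. So $v$ is outside the giant, and $(\partial g)_v=u1_o(v)$. Thus the tuple lies in the Sum relation of $\mathfrak A$ exactly when its image lies in that of $\mathfrak A^u$.

*Orbit tests.* Both structures have automorphism group $\Gamma_0$. By Lemma 5(a,b), $\gamma x=x'$ if and only if $\gamma(h*x)=h*x'$.

*Comprehension.* Let $I=\tau_0(\bar x)$, and extend $h$ to cover $\operatorname{sp}(I)$. By (ii), the induction hypothesis applies to $\tau_1$ and $\tau_2$ at $(\bar x,z)$ for every $z\in I$.

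The range of the comprehension in $\mathfrak A^u$ is $h*I$. Its elements are the objects $h'*z$ with $z\in I$ and $h'$ extending $h$. Such an element passes the test $\tau_2$ exactly when $z$ does. So the value in $\mathfrak A^u$ consists of all $h''*\tau_1(\bar x,z)$, where $z$ passes the test and $h''$ extends $h$. This set is $h*y$.

*Linear algebra.* Let $I$ be the index set, and extend $h$ to $Z=\operatorname{sp}(\bar x,I)$. Then $|Z|+6b\le\Delta$. The field is the same in both structures. By (ii), the induction hypothesis applies to the matrix entries, so corresponding matrices satisfy (3). By Lemma 7 the two tuples of matrices are simultaneously similar. They therefore give the same pure value.

*Iteration.* We may assume that $\bar x$ lists exactly the free variables. Fix a run $(y_i,O_i,z_i)$ in $\mathfrak A$. We show inductively that

* $y_i$ is $k$-local and $\iota(\bar x,y_i)\le\iota(\bar x)$;
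* some run in $\mathfrak A^u$ on $h*\bar x$ has $i$-th state $h_i*y_i$, where $h_i\in P(\operatorname{sp}(\bar x,y_i))$ agrees with $h$ on $\operatorname{sp}(\bar x)$.

Both statements hold for $y_0=\emptyset$. Assume them for $i$. By the induction hypothesis for $\tau_{\rm ch}$, the object $O_i$ is $k$-local. After extending $h_i$, the choice set in $\mathfrak A^u$ is $h_i*O_i$.

By Lemmas 3 and 5(c),
$$\operatorname{Aut}(\mathfrak A,\bar x,y_i)=\operatorname{Aut}(\mathfrak A^u,h*\bar x,h_i*y_i).$$
Both choice sets are invariant under this group. They have the same size, and elements that correspond under Lemma 5(d) have the same stabiliser. So one is an orbit exactly when the other is. If neither is, both iterations return $\emptyset$.

Otherwise $\iota(\bar x,y_i,z_i)=\iota(\bar x,y_i)$. In Setting I this is (iii). In Setting II it holds because $z_i=\emptyset$. Extend $h_i$ and choose $h_i*z_i$ in $\mathfrak A^u$.

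By the induction hypothesis for $\tau_{\rm step}$, the state $y_{i+1}$ is $k$-local. After a further extension, the next state in $\mathfrak A^u$ is $h_i*y_{i+1}$. By (i), $\iota(\bar x,y_{i+1})\le\iota(\bar x)$. Restricting $h_i$ gives $h_{i+1}$, which completes the inner induction.

By Lemma 5(b), the two runs stop at the same time. By the induction hypothesis for $\tau_{\rm out}$, their outputs are a $k$-local object $y'$ and $h'*y'$, where $h'$ agrees with $h$ on $\operatorname{sp}(\bar x)$. These outputs have the same stabiliser. Hence either both iterations return $\emptyset$, or both return their outputs and $y=y'$.

In the second case, $h'$ and $h$ differ on $\operatorname{sp}(\bar x,y)$ by an element of $K(\operatorname{sp}(\bar x))$, which fixes $y$. So $h'*y=h*y$. ∎

**Corollary 10.** If $\Pi$ has width at most $s$ on $\mathfrak A$, then it accepts $\mathfrak A$ if and only if it accepts $\mathfrak B$.

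*Proof.* Apply Proposition 9 to $\Pi$, the empty tuple, and a shift of charge $u^*$. By Lemma 5, $h*y=1$ exactly when $y=1$. ∎

## 8. Proofs of the theorems

**Proof of Theorem 1.** Take the class $\mathcal L$ with $D=6$. Suppose $\Pi$ decides it with width at most $N^{c_0}$ on all structures of size $N\ge2$. Build $\mathfrak A$ and $\mathfrak B$ in Setting I. By (1), $\Pi$ has width at most $s$ on $\mathfrak A$. Corollary 10 now contradicts Lemma 4. The statement about CPT+WSC follows from the simulation in Section 2. ∎

**Proof of Theorem 2.** In Setting II, each atom lies in boundedly many tuples of Succ and Sum. Encode these two relations by the usual incidence graph, with constant-size gadgets marking relation symbols and argument positions. This gives graphs $\mathcal G(\mathfrak A)$ and $\mathcal G(\mathfrak B)$ with $\Theta(|U|)$ vertices and degree bounded by an absolute constant. They are not isomorphic, by Lemma 4, since membership in $\mathcal L$ depends only on these two relations.

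Let $\Pi_0$ be a choiceless isomorphism test that does not use characteristic 2. Define a program $\Pi$ as follows. On input $\mathfrak X$, it constructs $\mathcal G(\mathfrak X)$, using tagged tuples as vertices. It then simulates $\Pi_0$ on that graph and a fixed pure copy of $\mathcal G(\mathfrak A)$.

The pure copy can be written using $\emptyset$, Pair and Union, with no variables. So the number $d$ of variables of $\Pi$ depends only on $\Pi_0$. The width of $\Pi$ is polynomial in $|U|$ and the width of $\Pi_0$.

The program $\Pi$ accepts $\mathfrak A$ and rejects $\mathfrak B$. By Corollary 10, its width exceeds $s=2^{\Theta(|U|)}$, where the constants depend only on $d$. So $\Pi_0$ has width $2^{\Omega(|U|)}$.

For the upper bound, a connected graph with $N$ vertices and degree at most $D'$ has at most $N(D'!)^N$ breadth-first orderings. A choiceless program can generate them all in parallel and take the least resulting adjacency matrix. Comparing the multisets of these matrices over the components decides isomorphism in time and width $2^{O(N)}$. ∎
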